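\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem \ref{T1}}
\newtheorem*{thmB}{Theorem \ref{T2}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Boundary slopes and the $n$--plane property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact orientable 3--manifold bounded by an incompressible
torus. Tao Li proved that injective surfaces with the 4--plane property have
only finitely many boundary slopes, provided that $M$ is irreducible and all
its closed incompressible surfaces are peripheral. We give a short
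combinatorial proof, based on Dilworth's theorem. It needs neither proviso, and
it applies to the $n$--plane property for every $n$. We also recover Li's
theorem on cubings of Dehn fillings, and find closed hyperbolic 3--manifolds of
arbitrarily large cubical dimension.
\end{abstract}

\maketitle

\section{Introduction}

Hatcher \cite{Ha} proved that the embedded essential surfaces in a 3--manifold
bounded by a torus have finitely many boundary slopes. For immersed surfaces
this fails \cite{Ba,Ma}, so one may ask how far from embedded a surface must be
before finiteness is lost. One measure comes from the work of Hass and Scott
\cite{HS} on topological rigidity. A $\pi_1$--injective surface $F\to M$ has
the \emph{$n$--plane property} if its universal cover lifts to embedded
surfaces in $\widetilde M$, called planes, no $n$ of which meet pairwise.

Call a compact properly immersed surface \emph{injective} if it is
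$\pi_1$--injective and $\partial$--injective. The second condition means that a
path in $F$ with ends in $\partial F$, if homotopic rel ends into $\partial M$,
is homotopic rel ends within $F$ into $\partial F$. The surface
\emph{realizes} a slope $s$ if $\partial F$ is embedded as a nonempty union of
curves of slope $s$. We prove:

\begin{thm}\label{T1}
Let $M$ be a compact orientable 3--manifold bounded by an incompressible torus,
and let $n\ge 2$. Only finitely many slopes are realized by injective surfaces
in $M$ with the $n$--plane property.
\end{thm}

The main theorem of Li \cite[Theorem 2]{Li} is the case in which $n=4$, $M$ is
irreducible, and every closed incompressible surface in $M$ is peripheral. His
proof, the only one we know, builds on work of Choi. Either the surfaces are
carried by finitely many immersed branched surfaces, and Hatcher's argument
applies, or pieces of least weight surfaces converge to an essential
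lamination. In the second case he finds a measured sublamination, shows that it
reaches $\partial M$, and analyses how the surfaces pass through it.

We also reduce to finitely many combinatorial types and finish with a form of
Hatcher's argument, but we use no least weight surfaces, branched surfaces or
laminations. (In particular we neither use nor reprove Li's theorem on branched
surfaces in closed manifolds, \cite[Theorem 1]{Li}.) The idea is as follows.
Number the sheets of an embedded normal surface along each edge of a
triangulation. When a sheet is followed from one edge to the next, its number
jumps by one of boundedly many amounts, and this fact alone is enough for
Hatcher's argument. With the $n$--plane property, the sheets crossing an edge
form a partially ordered set of width less than $n$. We show that such sets
still have a numbering with boundedly many different jumps. Apart from
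elementary topology, the proof quotes only Dilworth's theorem.

Li applied his theorem to show that, under the same hypotheses, only finitely
many Dehn fillings $M(s)$ have nonpositive cubings \cite[Theorem 3]{Li}.
Kropholler and O'Donnell \cite{KO} gave hyperbolic 3--manifold groups with no
geometric action on a 3--dimensional CAT(0) cube complex. Our argument works in
every dimension.

\begin{thm}\label{T2}
Let $M$ be as in Theorem~\ref{T1}, and suppose that $M$ is irreducible and that
every embedded incompressible torus in $M$ is peripheral. For each $d$, there
are only finitely many slopes $s$ such that $\pi_1(M(s))$ is infinite and acts
properly on a CAT(0) cube complex of dimension at most $d$. In particular, only
finitely many $M(s)$ have nonpositive cubings.
\end{thm}

Every closed hyperbolic 3--manifold group acts properly on some
finite-dimensional CAT(0) cube complex \cite{BW}. Theorem~\ref{T2}, applied to
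a hyperbolic knot exterior, shows that the dimension required is unbounded.

\medskip
\noindent\textbf{Acknowledgments}\quad Several ideas are borrowed. Describing
surfaces by their half-spaces follows Sageev \cite{Sa}. Dilworth's theorem was
applied to the half-spaces separating two points in \cite{BCGNW}. The closest
precedent we know for section~\ref{S3} is due to Beeker and Lazarovich
\cite{BL}. To bound the number of tracks in a pattern, they use a relation on
the hyperplanes of an interval in a square complex that changes only boundedly
with the interval. The lattice of maximum antichains is Dilworth's \cite{D2}.
Definition~\ref{D:graph} was suggested by the Dulmage--Mendelsohn decomposition
\cite{DM}, and the use of periodicity by Bulitko's lemma on word equations (see
\cite{Di}).

\section{Height functions}\label{S2}

Throughout, $M$ is as in Theorem~\ref{T1}, $\Gamma=\pi_1(M)$, and
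$A=\pi_1(\partial M)\cong\Z^2$ is a peripheral subgroup. For each slope $s$ we
fix an epimorphism $\phi\colon A\to\Z$ that kills $s$. The \emph{width} of a
poset is the largest size of an antichain.

Suppose $\Gamma$ acts on a set with a base point $o$. Let $\HH$ be an invariant
family of subsets, which we call half-spaces and order by inclusion. For
$x\in\Gamma$ we abbreviate $xo\in h$ to $x\in h$, and we put
\[
Q(x,y)=\{h\in\HH : x\in h,\ y\notin h\}\qquad(x,y\in\Gamma).
\]
Let $P$ be the set of half-spaces containing some, but not all, elements of
$A$.

\begin{definition}\label{D:system}
We call $\HH$ a \emph{$d$--system of slope $s$} if:
\begin{enumerate}
\item every $Q(x,y)$ is finite and has width at most $d$;
\item $P\neq\emptyset$, and each $h\in P$ has a \emph{sign} $\eps(h)=\pm1$ and
a \emph{level} $\ell(h)\in\Z$ such that, for $x\in A$, we have $x\in h$ if and
only if $\eps(h)\phi(x)\le\ell(h)$.
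\end{enumerate}
\end{definition}

An element $u\in A$ preserves signs, and
$\ell(uh)=\ell(h)+\eps(h)\phi(u)$. By (1), only finitely many half-spaces have
a given sign and level. We will see in section~\ref{S5} that the sides of the
planes of a surface as in Theorem~\ref{T1} form an $(n-1)$--system.

\begin{definition}\label{D:height}
A \emph{height function of complexity at most $N$} on a system assigns a real
number $p_h(x,y)$ to each $h\in Q(x,y)$, so that:
\begin{enumerate}
\item $p_{gh}(gx,gy)=p_h(x,y)$ for all $g\in\Gamma$;
\item for any $x,y,x',y'\in\Gamma$, the difference $p_h(x,y)-p_h(x',y')$ takes
at most $N$ values as $h$ ranges over $Q(x,y)\cap Q(x',y')$;
\item there are functions $\kappa\colon P\to\mathbb{R}$ and
$\rho\colon P\to[0,\infty)$ with
\[
p_h(x,y)=\kappa(h)-\rho(h)\eps(h)\phi(x)\qquad\text{for }x,y\in A,
\]
where $\rho$ is $A$--invariant, takes at most $N$ values, and is not
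identically zero.
\end{enumerate}
\end{definition}

Only the number of values is restricted here, not their size. The next
proposition is our form of Hatcher's argument.

\begin{proposition}\label{P:stokes}
For each $N$, the systems that have a height function of complexity at most $N$
have only finitely many slopes.
\end{proposition}

\begin{proof}
We use the bar complex, whose $k$--simplices are the $(k+1)$--tuples in
$\Gamma$ modulo left translation. If $a,b$ is a basis of $A$, the cycle
\[
\zeta=(1,a,ab)-(1,b,ab)
\]
represents the image of $\pm[\partial M]$ in $H_2(\Gamma)$. This class already
vanishes in $H_2(M)$, so $\zeta=\partial\xi$ for some finite 3--chain $\xi$. Fix
$\xi$, and let $\Sigma$ be the finite set consisting of the faces of its
simplices and the two triangles of $\zeta$.

Given a height function, extend each $p_h$ to an antisymmetric function on
$\Gamma\times\Gamma$ that is zero on the pairs not separated by $h$. Its
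coboundary is
\[
\delta p_h(x,y,z)=p_h(x,y)+p_h(y,z)+p_h(z,x).
\]
This is zero if $h$ contains all or none of $x,y,z$. In each of the other six
cases, one side of the triangle leaves $h$ and one enters $h$, so $\delta p_h$
is a difference as in Definition~\ref{D:height}(2). Thus, on a given triangle,
$\delta p_h$ takes at most $6N+1$ values as $h$ varies.

Let $R$ be the set of nonzero values of $\rho$. Let $V$ consist of $0$, the
numbers $\pm\delta p_h(\sigma)$ with $h\in\HH$ and $\sigma\in\Sigma$, and the
numbers $\pm r\phi(u)$ with $r\in R$ and $u\in\{a,b,ab\}$. The sizes of $R$ and
$V$ are bounded in terms of $N$ and $\xi$. Enumerate both sets. In terms of the
enumerations, record the element $0$, the map $v\mapsto-v$, the quadruples in
$V$ with $v_0-v_1+v_2-v_3=0$, and the three maps $r\mapsto r\phi(u)$. There are
only finitely many possible records, so it suffices to show that two systems
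with the same record have the same slope.

Use primes for the second system. The enumerations give a bijection
$r\mapsto r'$ from $R$ to $R'$, which we extend by $0'=0$, and an odd map
$\theta\colon V\to V'$. This map preserves the relations $v_0-v_1+v_2-v_3=0$
and satisfies
\begin{equation}\label{E:theta}
\theta(r\phi(u))=r'\phi'(u)\qquad(u=a,\ b,\ ab).
\end{equation}
For $\sigma\in\Sigma$, define a finite sum over the half-spaces of the
\emph{first} system,
\[
\omega(\sigma)=\sum_{h\in\HH}\theta\bigl(\delta p_h(\sigma)\bigr).
\]
It is unchanged by translating $\sigma$. On a simplex of $\xi$, the identity
$\delta\delta p_h=0$ is one of the relations preserved by $\theta$. Hence
$\omega(\zeta)=\omega(\partial\xi)=0$.

We now compute $\omega(\zeta)$ directly. For $h\in P$, let $f_h$ be the
antisymmetric function on $A\times A$ with $f_h(x,y)=\phi'(x)$ when
$h\in Q(x,y)$, and with $f_h(x,y)=0$ when $h$ does not separate $x$ and $y$.
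Suppose $h$ separates the vertices of a triangle $\sigma$ of $\zeta$. Let $x_1$
and $x_2$ be the endpoints in $h$ of the leaving side and the entering side
respectively. Then
$\delta p_h(\sigma)=-\rho(h)\eps(h)(\phi(x_1)-\phi(x_2))$, so \eqref{E:theta}
gives $\theta(\delta p_h(\sigma))=-\rho(h)'\eps(h)\,\delta f_h(\sigma)$.
Therefore $\omega=-\delta f$ on both triangles of $\zeta$, where
\[
f=\sum_{h\in P}\rho(h)'\,\eps(h)\,f_h .
\]
Let $m_\pm$ be the sum of $\rho(h)'$ over the half-spaces of sign $\pm1$ in one
level. It does not depend on the level, and $m=m_++m_-$ is positive. If
$\phi(x)\le\phi(y)$, then $\phi(y)-\phi(x)$ levels of each sign separate $x$
from $y$, and
\[
f(x,y)=\bigl(\phi(y)-\phi(x)\bigr)\bigl(m_+\phi'(x)+m_-\phi'(y)\bigr).
\]
It follows that $f(ux,uy)-f(x,y)=m\,\phi'(u)(\phi(y)-\phi(x))$ for all
$u,x,y\in A$. Thus
\begin{align*}
0=\omega(\zeta)&=\bigl(f(b,ab)-f(1,a)\bigr)-\bigl(f(a,ab)-f(1,b)\bigr)\\
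&=m\bigl(\phi(a)\phi'(b)-\phi(b)\phi'(a)\bigr).
\end{align*}
So $\phi'=\pm\phi$, and the slopes agree.
\end{proof}

It remains to find a height function on every $d$--system, with complexity
depending only on $d$.

\section{Dilworth graphs}\label{S3}

In this section all posets are finite and have width at most $d$. Here and in
section~\ref{S4}, \emph{bounded} means bounded by a function of $d$ alone.

An \emph{ideal} is a downward closed subset. A subset $J$ is \emph{convex} if
it contains everything lying between two of its elements. Equivalently,
$J=I'-I$ for some ideals $I\subset I'$. A \emph{graph} on a poset is a set of
directed edges $(x,y)$ with $x<y$. We write $G|_J$ for the set of edges of $G$
with both ends in $J$, and $G\approx G'$ if $G$ and $G'$ differ in a bounded
number of edges.

Let $Q$ have width $w\ge1$. Its antichains of size $w$ are called
\emph{maximum}, and we denote their union by $W(Q)$. Then $W(Q)$ has width $w$,
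and $Q-W(Q)$ has smaller width. Dilworth's theorem \cite{D1} states that a
finite poset of width $w$ can be partitioned into $w$ chains. We call this a
\emph{Dilworth partition}.

Given a Dilworth partition of $Q$ or of $W(Q)$, a maximum antichain $Z$ has one
coordinate $z_i$ in each chain. Write $Z\le Z'$ if every element of $Z$ is less
than or equal to some element of $Z'$. Whichever partition is used, this says
that $z_i\le z_i'$ for all $i$. In that case the convex hull $[Z,Z']$ of
$Z\cup Z'$ meets the $i$th chain in the \emph{segment} from $z_i$ to $z_i'$.
For any two maximum antichains, the coordinatewise minimum $Z\wedge Z'$ is
again an antichain, since $z_i<\min(z_j,z_j')$ would give $z_i<z_j$. The same
holds for the coordinatewise maximum $Z\vee Z'$.

A \emph{sweep} is a sequence $Z_0<\dots<Z_k$ of maximum antichains into which
no further one can be inserted. A sweep covers $W(Q)$. Indeed, if it missed an
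element $x$ of a maximum antichain $Y$, then one of $Y\wedge Z_0$,
$(Y\vee Z_i)\wedge Z_{i+1}$ and $Y\vee Z_k$ would contain $x$ and could be
inserted. So $Q-W(Q)$ is the union of the following convex sets, which we call
\emph{gaps}: the elements strictly below a member of $Z_0$, those strictly above
a member of $Z_k$, and the sets $[Z_i,Z_{i+1}]-(Z_i\cup Z_{i+1})$.

\begin{definition}\label{D:graph}
Let $E_0(Q)$ be the set of pairs $(x,y)$ such that $y$ immediately follows $x$
in a chain of some Dilworth partition of $W(Q)$. The \emph{Dilworth graph} of
$Q$ is defined recursively by $E(\emptyset)=\emptyset$ and
\[
E(Q)=E_0(Q)\cup E\bigl(Q-W(Q)\bigr).
\]
\end{definition}

No choice is made, so isomorphisms of posets preserve Dilworth graphs. The
recursion has at most $d$ stages, and hence $Q$ is covered by at most $d^2$
directed paths of $E(Q)$.

\begin{lemma}\label{L:thin}
Only a bounded number of edges of $E(Q)$ have exactly one end in a given convex
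set.
\end{lemma}

\begin{proof}
It is enough to bound the number of edges of $E_0(Q)$ that leave an ideal $I$.
Fix a sweep. Let $(x,y)$ be such an edge, and take a partition of $W(Q)$ in
which $y$ follows $x$. As the sweep covers $W(Q)$, there is an $i$ with
$x\in Z_i$ and $y\in Z_{i+1}$. No coordinate enters $I$ as $i$ increases, so
$|Z_{i+1}\cap I|<|Z_i\cap I|$. This happens for at most $w$ values of $i$, which
allows at most $w^3$ edges.
\end{proof}

The following proposition is the main step of the proof.

\begin{proposition}\label{P:stable}
If $J$ is convex in $Q$, then $E(Q)|_J\approx E(J)$.
\end{proposition}

\begin{proof}
Say that $J$ is \emph{good in $Q$} if the conclusion holds. We induct on the
width $w$ of $Q$, the case $w=0$ being trivial. A convex set that misses $W(Q)$
is good in $Q$, by the inductive hypothesis for $Q-W(Q)$. There is one other
basic case.

\begin{claim}
Let $I\subset I'$ be ideals, and let $Z\le Z'$ be maximum antichains with
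$|Z\cap I|=|Z'\cap I|$ and $|Z\cap I'|=|Z'\cap I'|$. Then
$K=[Z,Z']\cap(I'-I)$ is good in $Q$.
\end{claim}

\begin{proof}[Proof of the claim]
Take any Dilworth partition of $Q$ or of $W(Q)$. A segment running from $Z$ up
to $Z'$ cannot enter $I$ or $I'$, so by the hypothesis it cannot leave them
either. Thus $j=|Z\cap K|$ of the segments lie in $K$, and the others miss $K$.
In particular $K$ has width $j$, and we may assume that $j>0$.

We show that $W(K)=W(Q)\cap K$. If $Y$ is a maximum antichain of $K$, then
\[
(Z'\cap I)\ \cup\ Y\ \cup\ (Z-I')
\]
is a set of $w$ elements of $[Z,Z']$. Since $I$ and $I'$ are ideals, a relation
$x<y$ in this set would have $x\in Z'$ or $y\in Z$, which is impossible within
$[Z,Z']$. So the set is an antichain, and $Y\subset W(Q)$. Conversely, if
$x\in K$ lies in a maximum antichain $Y$ of $Q$, then the antichain
$(Y\vee Z)\wedge Z'$ contains $x$ and has $j$ elements in $K$. So $x\in W(K)$.

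Hence every Dilworth partition of $W(Q)$ restricts to one of $W(K)$. Every
Dilworth partition of $W(K)$ arises in this way: its chains begin at the
elements of $Z\cap K$ and end at those of $Z'\cap K$, so they can be spliced
into any partition of $W(Q)$ in place of the $j$ segments. Therefore
$E_0(Q)|_K=E_0(K)$. The remaining edges are handled by the inductive
hypothesis, because $K-W(K)=K-W(Q)$ is convex in $Q-W(Q)$.
\end{proof}

By Lemma~\ref{L:thin}, a convex set $J$ is good in $Q$ whenever it is the union
of a bounded number of convex sets $K$ that are good both in $Q$ and in $J$.
Indeed, all but a bounded number of the edges of $E(Q)|_J$ and of $E(J)$ then
lie within one of these sets, and there $E(Q)|_K\approx E(K)\approx E(J)|_K$.

\smallskip
\textbf{Case 1}\quad $J$ has width less than $w$.

Write $J=I'-I$ and fix a sweep of $Q$. The pair
$(|Z_i\cap I|,|Z_i\cap I'|)$ changes at most $2w$ times, so the sweep falls
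into at most $2w+1$ blocks on which it is constant. The poset $Q$ is covered by
the convex hulls of the blocks, the gaps between consecutive blocks, and the two
gaps at the ends. The intersections of these sets with $J$ are good in $Q$,
either by the claim or because they miss $W(Q)$. They are good in $J$ by
induction.

\smallskip
\textbf{Case 2}\quad $J$ has width $w$.

Let $Z$ and $Z'$ be the first and last terms of a sweep of $J$. Then $J$ is the
union of $[Z,Z']$ and two gaps of $J$. The set $[Z,Z']$ is good in $Q$ and in
$J$ by the claim, taking $I$ empty and $I'$ the whole poset. The two gaps have
width less than $w$, so they are good in $Q$ and in $J$ by Case~1.
\end{proof}

We now use the graph to number the elements of $Q$. An \emph{ancestor} of $x$
in a graph $G$ is a vertex from which a directed path, possibly of length zero,
leads to $x$. Let $\alpha_G(x)$ be the number of ancestors of $x$. Call $G$
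\emph{thin} if only a bounded number of its edges leave each ideal. Dilworth
graphs are thin, and so are their subgraphs and restrictions. For functions we
write $\alpha\sim\alpha'$ if $\alpha-\alpha'$ takes a bounded number of values.

\begin{lemma}\label{L:anc}
If $G$ and $G'$ are thin graphs on the same poset and $G\approx G'$, then
$\alpha_G\sim\alpha_{G'}$.
\end{lemma}

\begin{proof}
By passing through $G\cap G'$ one edge at a time, we may assume that $G'$ is
obtained from $G$ by deleting a single edge $e=(u,v)$. Let $I=\{y:y\le u\}$.
The two functions agree on $I$. For $x\notin I$, the ancestors of $x$ outside
$I$ are the same in both graphs. Let $S$ be the set of edges of $G$ that run
from $I$ to one of these ancestors. The $G$--ancestors of $x$ in $I$ are the
ancestors of the tails of the edges in $S$, and the $G'$--ancestors are obtained
in the same way from $S-\{e\}$. So $\alpha_G(x)-\alpha_{G'}(x)$ depends only on
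$S$, for which there are a bounded number of possibilities.
\end{proof}

\begin{corollary}\label{C:anc}
If $J$ is convex in $Q$, then $\alpha_{E(Q)}\sim\alpha_{E(J)}$ on $J$.
\end{corollary}

\begin{proof}
Delete the edges of $E(Q)$ with exactly one end in $J$. Lemmas \ref{L:thin} and
\ref{L:anc} show that $\alpha_{E(Q)}\sim\alpha_{E(Q)|_J}$ on $J$. Now apply
Proposition~\ref{P:stable} and Lemma~\ref{L:anc}.
\end{proof}

\section{Limits of Dilworth graphs}\label{S4}

Corollary~\ref{C:anc} will give condition (2) of Definition~\ref{D:height}. For
condition (3) we use the fact that the half-spaces along the boundary are
periodic.

Fix a $d$--system. Let $P_+\subset P$ be the set of half-spaces of sign $+1$,
and suppose that it is nonempty. Everything below applies to the sign $-1$ after
replacing $\phi$ by $-\phi$. Choose $t\in A$ with $\phi(t)=1$. The level is an
order-preserving function on $P_+$, and $t$ raises it by one. For $i<j$, the
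convex set
\[
P[i,j)=\{h\in P_+: i\le\ell(h)<j\}=Q(t^i,t^j)
\]
is finite and has width at most $d$. We call it a \emph{window}.

\begin{lemma}\label{L:limit}
There is an $A$--invariant graph $G$ on $P_+$ whose restriction to each window
$J$ is thin, satisfies $G|_J\approx E(J)$, and contains at most $d^2$ directed
paths that together cover $J$.
\end{lemma}

\begin{proof}
Let $G_k=E(P[0,k))$. This graph is invariant under $\ker\phi$, and
$tG_k=E(P[1,k+1))$. By Proposition~\ref{P:stable}, the restrictions of $G_k$
and $tG_k$ to $P[1,k)$ differ in a bounded number of edges. So they agree
exactly on some window $P[c_k-r_k,c_k+r_k)$ in $P[1,k)$, where $r_k\to\infty$.
Since windows are finite, a subsequence of the graphs $t^{-c_k}G_k$ is
eventually constant on every window. Its limit $G$ is invariant under $t$ and
$\ker\phi$, hence under $A$. For each window $J$, the graph $G|_J$ is the
restriction of the Dilworth graph of a larger window. The three properties now
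follow from section~\ref{S3}.
\end{proof}

For $h\in P_+$ and $i\le\ell(h)$, let $q_i(h)$ be the number of
$G$--ancestors of $h$ of level at least $i$.

\begin{lemma}\label{L:linear}
There is an $A$--invariant function $\rho\colon P_+\to[0,\infty)$, not
identically zero and with a bounded number of values, such that
\begin{equation}\label{E:linear}
q_i(h)-q_{\ell(h)}(h)-\rho(h)\bigl(\ell(h)-i\bigr)
\end{equation}
takes a bounded number of values as $h$ and $i$ vary.
\end{lemma}

\begin{proof}
Let $D$ be the set of edges of $G$ from a negative level to a nonnegative one.
Its size is bounded, because $G$ is thin on every window. For $i\le\ell(h)$ put
\[
S_i=\{e\in D: t^ie\text{ ends at an ancestor of }h\}.
\]
The ancestors of $h$ of level less than $i$ are exactly the ancestors of the
tails of the edges in $t^iS_i$. So $S_i$ determines $q_{i-1}(h)-q_i(h)$. It
also determines $S_{i-1}$, since an edge of $t^{i-1}D$ either ends at level
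$i-1$ or belongs to $t^iD$. As $G$ is invariant under $t$, we can write
\[
q_{i-1}(h)-q_i(h)=\nu(S_i),\qquad S_{i-1}=\Phi(S_i),
\]
where the functions $\nu$ and $\Phi$ depend on neither $h$ nor $i$.

The orbit of $S_{\ell(h)}$ under $\Phi$ ends in a cycle. Let $\rho(h)$ be the
mean of $\nu$ over that cycle. Then $\rho$ takes at most $2^{|D|}$ values, and
it is $A$--invariant because $\rho(h)=\lim_{k\to\infty}q_{\ell(h)-k}(h)/k$. The
quantity \eqref{E:linear} is the sum of $\nu(S_j)-\rho(h)$ over
$i<j\le\ell(h)$. Complete cycles contribute zero, so the sum depends only on
the pair $(S_{\ell(h)},S_i)$ and takes at most $4^{|D|}$ values.

If $\rho$ were identically zero, then $q_i(h)$ would take only finitely many
values, since all levels have the same finite size. But $P[0,k)$ contains a
directed path with at least $k/d^2$ vertices, for every $k$.
\end{proof}

\begin{proposition}\label{P:height}
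Every $d$--system has a height function of bounded complexity.
\end{proposition}

\begin{proof}
For $h\in Q(x,y)$ put $\hat p_h(x,y)=\alpha_{E(Q(x,y))}(h)$. This is
$\Gamma$--invariant. The set $Q(x,y)\cap Q(x',y')$ is convex both in $Q(x,y)$
and in $Q(x',y')$. So by Corollary~\ref{C:anc}, $\hat p$ satisfies
Definition~\ref{D:height}(2) with $N$ bounded.

Now let $x,y\in A$ with $\phi(x)\ne\phi(y)$. Then $Q(x,y)$ is a window of
half-spaces of a single sign $\eps$, and its lowest level is $\eps\phi(x)$. With
$q$ and $\rho$ as constructed for that sign, define
\[
p_h(x,y)=q_{\ell(h)}(h)+\rho(h)\bigl(\ell(h)-\eps\phi(x)\bigr).
\]
This has the form required by Definition~\ref{D:height}(3). As functions of
$h\in Q(x,y)$, we have $\hat p_h(x,y)\sim q_{\eps\phi(x)}(h)$ by Lemmas
\ref{L:limit} and \ref{L:anc}, and $q_{\eps\phi(x)}(h)\sim p_h(x,y)$ by
Lemma~\ref{L:linear}.

The formula for $p$ is $A$--invariant, so it extends $\Gamma$--invariantly to
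all pairs $x,y$ lying in a common left coset of $A$. On the other pairs let
$p=\hat p$. Then $p\sim\hat p$ on every $Q(x,y)$, so condition (2) still holds
with a larger bounded $N$.
\end{proof}

Propositions \ref{P:stokes} and \ref{P:height} together give:

\begin{corollary}\label{C:finite}
For each $d$, the $d$--systems have only finitely many slopes.\qed
\end{corollary}

\section{Surfaces and cubings}\label{S5}

Both theorems now follow by exhibiting a system.

\begin{thmA}
Let $M$ be a compact orientable 3--manifold bounded by an incompressible torus,
and let $n\ge 2$. Only finitely many slopes are realized by injective surfaces
in $M$ with the $n$--plane property.
\end{thmA}

\begin{proof}
Let $F$ be such a surface, realizing $s$. Each of its planes is connected and
properly embedded in the simply connected manifold $\widetilde M$, so its
complement has two components, its sides. Let $\HH$ be the set of sides of all
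the planes. Let $B$ be the component of $\partial\widetilde M$ stabilized by
$A$, and choose $o\in B$ on none of the planes. By Corollary~\ref{C:finite}, it
suffices to check that $\HH$ is an $(n-1)$--system of slope $s$.

Since $F$ is compact, a path from $xo$ to $yo$ meets only finitely many planes.
So $Q(x,y)$ is finite. If two disjoint planes both separate $xo$ from $yo$, then
their sides containing $xo$ are nested. An antichain in $Q(x,y)$ therefore comes
from distinct planes that meet pairwise, and so it has fewer than $n$ elements.

A path in a plane with both ends on $B$ is homotopic rel ends into $B$. By
$\partial$--injectivity, its ends lie on the same boundary line of the plane.
So each plane either misses $B$ or meets it in a single line, and in the second
case the two halves of $B$ lie on opposite sides. The second case occurs
because $\partial F\ne\emptyset$. Such a line covers a simple closed curve of
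slope $s$. Its translates under $A$ cut $B$ into a sequence of strips, which
$x\in A$ shifts by $\phi(x)$ places. Hence the line divides the orbit $Ao$ into
$\{xo:\phi(x)\le c\}$ and $\{xo:\phi(x)>c\}$ for some integer $c$, as
Definition~\ref{D:system}(2) requires.
\end{proof}

For cube complexes we quote the following facts. Each hyperplane of a CAT(0)
cube complex $X$ has two sides, finitely many hyperplanes separate two given
vertices, a combinatorial geodesic crosses each hyperplane at most once, and at
most $\dim X$ hyperplanes cross pairwise \cite{Sa}. After cubical subdivision,
an automorphism of $X$ with no fixed point translates a combinatorial geodesic
line \cite{Hag}.

\begin{lemma}\label{L:cube}
For each $d$, there are only finitely many slopes $s$ such that $\pi_1(M(s))$
acts on a CAT(0) cube complex of dimension at most $d$ in such a way that the
core of the filling solid torus has no fixed point.
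\end{lemma}

\begin{proof}
Let $\Gamma$ act through $\pi_1(M(s))$. Then $\ker\phi$ acts trivially, and an
element $t\in A$ with $\phi(t)=1$ acts as the core. Subdivide, choose a vertex
$o$ on a geodesic line translated by $t$, and let $\HH$ be the set of sides of
the hyperplanes. Incomparable members of $Q(x,y)$ are bounded by crossing
hyperplanes, which gives Definition~\ref{D:system}(1). For $x\in A$, the points
$xo=t^{\phi(x)}o$ lie along the line in the order given by $\phi$. Since no
hyperplane crosses the line twice, (2) also holds. Now apply
Corollary~\ref{C:finite}.
\end{proof}

\begin{thmB}
Let $M$ be as in Theorem~\ref{T1}, and suppose that $M$ is irreducible and that
every embedded incompressible torus in $M$ is peripheral. For each $d$, there
are only finitely many slopes $s$ such that $\pi_1(M(s))$ is infinite and acts
properly on a CAT(0) cube complex of dimension at most $d$. In particular, only
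finitely many $M(s)$ have nonpositive cubings.
\end{thmB}

\begin{proof}
In a proper action, an element of infinite order has no fixed point. By
Lemma~\ref{L:cube}, it is enough to show that, with finitely many exceptions,
the core has infinite order whenever $\pi_1(M(s))$ is infinite.

By Thurston's hyperbolization theorem \cite{Th}, $M$ is either hyperbolic of
finite volume or Seifert fibered. In the first case, his Dehn surgery theorem
says that all but finitely many $M(s)$ are hyperbolic, with the core a closed
geodesic. In the second case, the fibration extends over $M(s)$ unless $s$ is
the slope of a fiber, and a regular fiber is then homotopic to a power of the
core. A regular fiber has infinite order when the fundamental group is infinite
\cite[Lemma 3.2]{Sc}.

Finally, if $M(s)$ has a nonpositive cubing, then its universal cover is a
3--dimensional CAT(0) cube complex \cite{Gr}. This cover is contractible, so
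$\pi_1(M(s))$ is infinite, and the action by deck transformations is proper.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M Baker, \emph{On boundary slopes of immersed incompressible
surfaces}, Ann. Inst. Fourier 46 (1996) 1443--1449.

\bibitem{BL} B Beeker, N Lazarovich, \emph{Resolutions of CAT(0) cube complexes
and accessibility properties}, arXiv:1411.0902.

\bibitem{BW} N Bergeron, D\,T Wise, \emph{A boundary criterion for cubulation},
Amer. J. Math. 134 (2012) 843--859.

\bibitem{BCGNW} J Brodzki, S\,J Campbell, E Guentner, G\,A Niblo, N\,J Wright,
\emph{Property A and CAT(0) cube complexes}, J. Funct. Anal. 256 (2009)
1408--1431.

\bibitem{Di} V Diekert, \emph{Makanin's algorithm}, in: M Lothaire, Algebraic
combinatorics on words, Cambridge Univ. Press (2002).

\bibitem{D1} R\,P Dilworth, \emph{A decomposition theorem for partially ordered
sets}, Ann. of Math. 51 (1950) 161--166.

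\bibitem{D2} R\,P Dilworth, \emph{Some combinatorial problems on partially
ordered sets}, Proc. Sympos. Appl. Math. 10 (1960) 85--90.

\bibitem{DM} A\,L Dulmage, N\,S Mendelsohn, \emph{Coverings of bipartite
graphs}, Canad. J. Math. 10 (1958) 517--534.

\bibitem{Gr} M Gromov, \emph{Hyperbolic groups}, in: Essays in group theory,
MSRI Publ. 8, Springer (1987) 75--263.

\bibitem{Hag} F Haglund, \emph{Isometries of CAT(0) cube complexes are
semi-simple}, arXiv:0705.3386.

\bibitem{HS} J Hass, P Scott, \emph{Homotopy equivalence and homeomorphism of
3--manifolds}, Topology 31 (1992) 493--517.

\bibitem{Ha} A Hatcher, \emph{On the boundary curves of incompressible
surfaces}, Pacific J. Math. 99 (1982) 373--377.

\bibitem{KO} R Kropholler, C O'Donnell, \emph{Groups with arbitrary cubical
dimension gap}, arXiv:1912.05055.

\bibitem{Li} T Li, \emph{Boundary curves of surfaces with the 4--plane
property}, Geom. Topol. 6 (2002) 609--647.

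\bibitem{Ma} J Maher, \emph{Virtually embedded boundary slopes},
arXiv:math/9901041.

\bibitem{Sa} M Sageev, \emph{Ends of group pairs and non-positively curved cube
complexes}, Proc. London Math. Soc. 71 (1995) 585--617.

\bibitem{Sc} P Scott, \emph{The geometries of 3--manifolds}, Bull. London Math.
Soc. 15 (1983) 401--487.

\bibitem{Th} W\,P Thurston, \emph{Three dimensional manifolds, Kleinian groups
and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982) 357--381.

\end{thebibliography}

\end{document}
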